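\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{{\rm e}}
\newcommand{\df}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\be}{{\mathbf e}}
\newcommand{\Lip}{\mathrm{Lip}}

\title[Quasi-powers with a fixed denominator]{Quasi-powers expansions for continued fractions with a fixed denominator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bettin and Drappeau proved a quasi-powers expansion for the characteristic function of Birkhoff sums of the Gauss map at rational points, on average over the denominators. We show that it holds for each individual denominator $q$, to infinite order at the origin and up to an error $\exp(-(\log q)^{1-o(1)})$.

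Consequently, every moment of the length of Euclid's algorithm at $a/q$, or of the central modular symbols of a cusp form, is a polynomial in $\log q$ up to an error of that size. The main step is to show that $a/q$, $\bar a/q$ and the lattice attached to $a/q$ are jointly independent, even when the first two are observed at scales barely above $1/q$.
\end{abstract}

\maketitle

\section{Value distribution along one denominator}

Let $T(x)=\{1/x\}$ be the Gauss map, and let $r(x)$ be the number of iterations which send a rational $x\in(0,1)$ to $0$. Given cost functions $\phi_j:(0,1]\to\R^d$ depending only on the parity of $j$, put
$$S(x)=\sum_{j=1}^{r(x)}\phi_j(T^{j-1}x).$$
Such sums describe the costs of Euclid's algorithm and the values of quantum modular forms of weight $0$. Extending work of Baladi and Vall\'ee \cite{BV}, Bettin and Drappeau \cite[Theorem 3.1]{BD} proved the following under the mild hypothesis \eqref{hyp} below. There are $t_0,\delta>0$ and functions $U,V$, both $O(\|t\|^c)$ for some $c>0$, such that
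\begin{equation}\label{BD}
\frac1{|\Omega_Q|}\sum_{x\in\Omega_Q}\e^{i\langle t,S(x)\rangle}=\exp\{U(t)\log Q+V(t)+O(Q^{-\delta})\}\qquad(\|t\|\le t_0).
\end{equation}
Here $\Omega_Q$ is the set of rationals in $(0,1]$ of denominator at most $Q$, and $S(1)=0$.

We ask what remains of \eqref{BD} for a single denominator. Write
$$\E_q^*(f)=\frac1{\varphi(q)}\sum_{0<a<q,\ (a,q)=1}f(a/q).$$
Concentration estimates for this average are given in \cite{ABH,DKMS}. Kim and Lee \cite{KL} have recently proved the central limit theorem for Lipschitz costs and for modular symbols of weight $2$; see \cite{Ca} for Dedekind sums. A limit law detects only the leading behaviour of $U$ at the origin, and does not detect $V$. For this reason a central portion of the continued fraction may be discarded in \cite{KL}. We keep this portion, and recover $U$ and $V$ to all orders. For primes, our result reads as follows.

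\begin{theorem}\label{th:prime}
Assume \eqref{hyp}. For every $A>0$, all primes $q\ge17$ and all $\|t\|\le t_0$,
$$\E_q^*\big(\e^{i\langle t,S\rangle}\big)=\big(1+\tfrac12U(t)\big)\e^{U(t)\log q+V(t)}+O_A\big(\|t\|^A+q^{-1/(\log\log q)^{13}}\big).$$
\end{theorem}

Arbitrary denominators are covered by Theorem \ref{th:main}. One expects the error term to be $O(q^{-\delta})$ for $t_0$ small enough. We do not prove this. In particular, for a fixed $t\ne0$ our error term is small but does not tend to zero.

\section{Applications}

Throughout, $q\ge16$ is an arbitrary integer, and $\mathcal E(q)=q^{-1/(\log\log q)^{14}}$.

\subsection{The Euclidean algorithm}
The mean of $r(a/q)$ was found by Heilbronn \cite{He}, and with its constant term by Porter \cite{Po}. Bykovskii \cite{By} bounded the variance by $O(\log q)$. We obtain the analogue of Porter's formula for all moments.

\begin{theorem}\label{th:euclid}
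For every $k\ge1$ there is a polynomial $P_k$ such that
$$\E_q^*(r^k)=P_k(\log q)+O_k(\mathcal E(q)).$$
The $k$-th cumulant of $r(a/q)$ is $u_k\log q+v_k+O_k(\mathcal E(q))$, for constants $u_k,v_k$.
\end{theorem}

\subsection{Modular symbols}
Let $f=\sum a_n\e^{2\pi inz}$ be a cusp form of weight $w$ for $SL_2(\Z)$. Let $\langle x\rangle_f$ be the value of $\sum a_n\e^{2\pi inx}n^{-s}$ at $s=w/2$, defined by analytic continuation. In the analogous case of weight $2$, the first two moments over a prime denominator are evaluated in \cite[Chapter 9]{BFK}, the second being a second moment of twisted $L$-functions. We know of no earlier formula with error $o(1)$ for all moments.

\begin{theorem}\label{th:symb}
For all $k,l\ge0$ there is a polynomial $P_{f,k,l}$ such that
$$\E_q^*\Big(\langle x\rangle_f^{\,k}\,\overline{\langle x\rangle}_f^{\,l}\Big)=P_{f,k,l}(\log q)+O_{f,k,l}(\mathcal E(q)).$$
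\end{theorem}

\subsection{Costs with heavy tails}
For the sum of the partial quotients, or the alternating sum which governs Dedekind sums, moments do not describe the distribution. Smooth statistics can still be evaluated to any logarithmic precision.

\begin{theorem}\label{th:smooth}
Assume \eqref{hyp} with $d=1$. Fix $A,\eps>0$ and a Schwartz function $g$, and let $\hat g(t)=\int g(x)\e^{-itx}\df x$. Uniformly for $y\in\R$ and $\Delta\ge(\log q)^\eps$,
$$\E_q^*\,g\Big(\frac{S-y}\Delta\Big)=\frac\Delta{2\pi}\int_{-t_0}^{t_0}\hat g(\Delta t)\big(1+\tfrac12U(t)\big)\e^{U(t)\log q+V(t)-ity}\df t+O((\log q)^{-A}).$$
\end{theorem}

\section{Overview}

\subsection{Reduction to a trilinear estimate}
The beginning of the continued fraction of $a/q$ is read from $a/q$, and its end from $\bar a/q$, where $a\bar a\equiv1\pmod q$. This observation is also the starting point of \cite{KL}. The middle is read from the point
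$$\Lambda_a=q^{-1/2}\{(u,v)\in\Z^2:\ v\equiv au\!\!\pmod q\}$$
of the space $X$ of unimodular lattices in $\R^2$. We give $X$ its invariant probability measure $\mu$, and the distance induced by a right-invariant Riemannian metric on $SL_2(\R)$.

For a function $F$ on $X$ or on $\R/\Z$, let $\varpi(F,h)$ be the integral over $x$ of the diameter of $F(B(x,h))$, where $B(x,h)$ is the open ball. Put $\theta_q=q/\varphi(q)$.

\begin{theorem}\label{th:tri}
There is an absolute $c_0\in(0,1)$ with the following property. Let $16\le N\le q^{c_0}$ and $\lambda=\theta_q\log\log N$. Let $F,G$ on $\R/\Z$ and $H$ on $X$ be measurable functions bounded by $1$, with $\varpi(F,N^3/q),\ \varpi(G,N^3/q)\le N^{-3}$. Then
$$\E_q^*\Big(F\Big(\frac aq\Big)G\Big(\frac{\bar a}q\Big)H(\Lambda_a)\Big)=\int F\int G\int H+O\big(\theta_q^2\,\varpi(H,N^{-c_0})+N^{-1/\lambda^6}\big).$$
\end{theorem}

For fixed $F,G,H$, joint equidistribution is known from \cite{ELS}, and for prime $q$ from \cite{FKM}. For $H=1$ and $N=q^\eps$, there is a power-saving estimate in \cite[Theorem D]{KL}. What we need is all three functions, with $F$ and $G$ oscillating on a scale close to $1/q$.

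The proof runs as follows. Suppose that $H$ has mean zero and correlates with a product $FG$. Since the set of numerators is invariant under dilations, many products of dilates of $H$ do the same. Spectral bounds for Hecke operators show that these products are almost orthogonal. On the other hand, a trace computation shows that few almost orthogonal functions can correlate with such products.

Dilation invariance is also the basis of \cite{ELS}, where it is combined with measure rigidity. We use it through cubic averages in the manner of Gowers and Host--Kra \cite{HK}. The trace computation is modelled on the moment method for sums of random matrices. The use of mixing along discrete horocycles follows Venkatesh \cite{Ve}.

Theorem \ref{th:tri} requires a gap between the digits seen by $H$ and those seen by $F$ and $G$. We create it by inclusion--exclusion over several possible gaps, which costs a high power of $\|t\|$.

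\subsection{Statement of the main result}
Let $I_n=(\frac1{n+1},\frac1n]$. The hypothesis of \cite{BD} is that, for some $\alpha_0>0$ and $\kappa_0,\lambda_0\in(0,1]$, and for $j=1,2$,
\begin{equation}\label{hyp}
\sum_{n\ge1}\frac1{n^2}\Big(\sup_{I_n}\|\phi_j\|^{\alpha_0}+\sup_{x\ne x'\in I_n}\frac{\|\phi_j(x)-\phi_j(x')\|^{\lambda_0}}{|x-x'|^{\kappa_0\lambda_0}}\Big)<\infty .
\end{equation}

\begin{theorem}\label{th:main}
Assume \eqref{hyp}, and let $t_0,U,V$ be as in \eqref{BD}. There is $C=C(\alpha_0)$ such that for every $A>0$, all $q\ge16$ and all $\|t\|\le t_0$,
$$\E_q^*\big(\e^{i\langle t,S\rangle}\big)=\big(1+\tfrac12U(t)\big)\e^{U(t)\log q+V(t)}+O_A\big((\theta_q^C\|t\|)^A+q^{-1/(\log\log q)^{13}}\big).$$
\end{theorem}

Recall that $\theta_q\ll\log\log q$. Since $\theta_q\le2$ for primes, Theorem \ref{th:prime} is a special case.

\begin{corollary}\label{cor}
Assume \eqref{hyp} with $d=1$, and that $\phi_j(x)\ll x^{-1/\alpha}$ for some $\alpha>k$. Then $\E_q^*(S^k)$ is a polynomial in $\log q$, and the $k$-th cumulant of $S$ is an affine function of $\log q$, up to errors $O(\mathcal E(q))$.
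\end{corollary}

\begin{remark}\leavevmode
\begin{itemize}
\item In \cite{BD} the costs may have any period in $j$. We allow the periods $1$ and $2$, which cover all the applications given there.
\item We use the flattening theorem from Zhang's preprint \cite{Zh}, stated in Section \ref{sec:bil}. For squarefree $q$, the case needed is due to Bourgain, Gamburd and Sarnak \cite{BGS}.
\end{itemize}
\end{remark}

\subsection*{Notations}
The symbol $\E$ denotes the uniform average on a finite set, and $L^2$ norms refer to probability measures unless stated otherwise. Implied constants are absolute in Sections \ref{sec:lem} and \ref{sec:tri}. Afterwards they may depend on the costs and on $A$, $B$, $k$.

\section{Lemmas}\label{sec:lem}

\subsection{Lattices with a level structure}
For squarefree $M$, let $X_M\simeq SL_2(\R)/\Gamma_0(M)$ be the space of pairs $(\Lambda,\Lambda')$ with $\Lambda\in X$ and $\Lambda'\subset\Lambda$ of index $M$. Its measure $\mu$ and its distance are defined as for $X$. We write $\|f\|_{\Lip}$ for the supremum norm plus the Lipschitz constant.

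For $e\mid M$, let $\Lambda^{(e)}=\Lambda'+e\Lambda$, which has index $e$ in $\Lambda$. When $eM'\mid M$, define
$$\pi_e:X_M\to X_{M'},\qquad(\Lambda,\Lambda')\mapsto\operatorname{diag}(1/e,1)\,(\Lambda^{(e)},\Lambda^{(eM')}).$$
These maps preserve $\mu$, are $O(e)$-Lipschitz, and satisfy $\pi_e\pi_{e'}=\pi_{ee'}$.

Suppose that $(M,q)=1$, and let $\PP=\PP^1(\Z/q\Z)$, so that $|\PP|\le\theta_q^2\varphi(q)$. For $z\in\PP$ let $L_z\subset\Z^2$ be the preimage of the line $z$, and put
$$y_z=q^{-1/2}\big(L_z,\ L_z\cap(M\Z\times\Z)\big)\in X_M.$$
The point $y_{[1:a]}$ lies above $\Lambda_a$. With $e\cdot[u:v]=[u:ev]$, we have
\begin{equation}\label{equiv}
\pi_e(y_z)=y_{e\cdot z},\qquad y_{\gamma z}=\gamma y_z\quad(\gamma\in SL_2(\Z),\ \gamma\equiv1\bmod M).
\end{equation}

\begin{lemma}\label{lem:spec}\leavevmode
\begin{enumerate}
\item If $f_0,f_1$ are bounded by $1$ on $X_{M/e}$, then
$$\Big|\int_{X_M}(f_0\circ\pi_1)(f_1\circ\pi_e)-\int f_0\int f_1\Big|\le\prod_{p\mid e}2p^{-1/4}.$$
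\item If $\int_{X_M}f=0$ and $g\in SL_2(\R)$, then $\langle f\circ g,f\rangle\ll\|g\|^{-1/3}\|f\|_{\Lip}^2$.
\item For $f$ on $X_M$, we have $\E_{z\in\PP}f(y_z)=\int f+O(Mq^{-1/20}\|f\|_{\Lip})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $n$ coprime to the level, let $T_n$ average over the rescaled sublattices with cyclic quotient of order $n$. By the exponent $1/4$ towards the Ramanujan conjecture, its norm on functions of mean zero is at most $2p^{-1/4}$ for $n=p$ prime, and is $O(n^{-1/5})$ in general; see \cite{COU}.

In (1), the first integral pairs $f_0$ with $T_e$ applied to a translate of $f_1$, and $T_e=\prod_{p\mid e}T_p$. Assertion (2) is the decay of matrix coefficients implied by Selberg's bound $3/16$; see \cite[Section 9]{Ve}. In (3), the average is the value of $T_qf$ at $(\Z^2,M\Z\times\Z)$. The operator $T_q$ does not increase Lipschitz constants, and the ball of radius $\rho\le1$ about this point has measure $\gg\rho^3M^{-2}$. The error is therefore $\ll(\rho+M\rho^{-3/2}q^{-1/5})\|f\|_{\Lip}$, and we take $\rho=q^{-1/20}$.
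\end{proof}

\subsection{A bilinear estimate}\label{sec:bil}
Let $\PP^+=\{[1:a]\}$ and $\PP^-=\{[b:1]\}$, both identified with $\Z/q\Z$. Their intersection consists of the $\varphi(q)$ points $[1:a]=[\bar a:1]$. The matrices
$$u^+(n)=\begin{pmatrix}1&0\\n&1\end{pmatrix},\qquad u^-(n)=\begin{pmatrix}1&n\\0&1\end{pmatrix}$$
act on $\PP^+$ and $\PP^-$ respectively as translation by $n$. Put $P_R^\pm F=\E_{1\le n\le R}\,F\circ u^\pm(Mn)$.

We call a function $F$ on $\PP$ \emph{$\pm$-stable} if it is supported on $\PP^\pm$, bounded by $1$, and satisfies $\|F\circ u^\pm(Mn)-F\|_2\le1/N$ for $|n|\le N$. Its mean over $\PP^\pm$ is denoted $m(F)$.

\begin{lemma}\label{lem:bil}
There is an absolute $\delta_0\in(0,1)$ such that if $2\le M\le N^{\delta_0}$, $(M,q)=1$, $F$ is $+$-stable and $G$ is $-$-stable, then
$$\E_\PP(FG)=\frac{\varphi(q)}{|\PP|}m(F)m(G)+O(N^{-\delta_0}).$$
\end{lemma}

This is an application of the Bourgain--Gamburd method \cite{BG}, along the lines of \cite{MMS,Zh,KL}. We give the proof because we need uniformity in $M$, and $N$ arbitrarily small compared with $q$. We quote two results.

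\begin{itemize}
\item \emph{Flattening} (\cite{Zh}, restated in \cite[Theorem 2.1]{KL}). For $\kappa>0$ there are $\omega_0,\eta>0$ with the following property. Let $n$ be large, and let $\nu$ be a probability measure on $SL_2(\Z/n\Z)$. Suppose that
\begin{equation}\label{nonconc}
\nu\{x:\operatorname{Tr}(Bx)\equiv b\!\!\pmod e\}<e^{-\kappa}
\end{equation}
for all matrices $B$ primitive modulo $n$, all $b$, and all $e\mid n$ with $e>n^{\omega_0}$. Then, for the counting norm, $\|\nu\|_2\le n^{-11/8}$ or $\|\nu*\nu\|_2<n^{-\eta}\|\nu\|_2$.
\item \emph{Dimensions} (see the proof of \cite[Lemma 2.3]{KL}). We have an invariant orthogonal decomposition $L^2(\PP)=\bigoplus_{n\mid q}V_n$, where $V_n$ consists of functions factoring through $\PP^1(\Z/n\Z)$, and the irreducible constituents of $V_n$ have dimension at least $n^{1-o(1)}$.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{lem:bil}]
We may assume that $N$ is large. Take $\kappa=10^{-4}$, $\omega_0\le1$ and $R=\lfloor N^{\omega_0/400}\rfloor$, and assume $M\le R$. We first show that for some absolute $c>0$,
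\begin{equation}\label{gap}
\|(P_R^-)^*P_R^+\|_{V_n}\le R^{-c}\qquad(n>\sqrt N).
\end{equation}
The matrices $u^\pm(M)$ generate a free group. The operator in \eqref{gap} comes from a probability measure $\nu_0$ on this group. Let $\nu=\tilde\nu_0*\nu_0$, where $\tilde\nu_0(g)=\nu_0(g^{-1})$. It is supported on matrices of norm at most $R^9$.

In the regular representation, let $\Pi$ project onto the reduced words beginning with a nonzero power of $u^+(M)$. By disjointness of supports, $(1-\Pi)P_R^+$ and $(P_R^-)^*\Pi$ have norm at most $R^{-1/2}$. So $\nu$ has norm at most $4/R$. Hence $\sigma=\nu^{*k}$ gives mass at most $\rho=(4/R)^k$ to each coset of an amenable subgroup.

Let $p_j$ be the supremum of $\sigma^{*(j+1)}(V)$ over affine subspaces $V\subset M_2(\R)$ of dimension at most $j$. Then $p_0\le\rho$. Let $1\le j\le3$. If $V$ meets $SL_2$, its stabiliser under left multiplication is a proper algebraic subgroup of $SL_2$, hence virtually solvable. By Cauchy--Schwarz,
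$$\sigma^{*(j+1)}(V)^2\le\sum_{g,g'}\sigma(g)\sigma(g')\,\sigma^{*j}(g^{-1}V\cap g'^{-1}V)\le p_{j-1}+\rho.$$
It follows that $p_3\le2\rho^{1/8}$.

Given $e>n^{\omega_0}$, take $k=\lfloor\log e/(200\log R)\rfloor\ge1$. Consider five matrices $x$ in the support of $\nu^{*4k}$ which satisfy the congruence in \eqref{nonconc}. The determinant of the five vectors $(x,1)$ is divisible by $e$, and is at most $120R^{144k}<e$ in size. It therefore vanishes. So all such $x$ lie in an affine hyperplane, and their mass is at most $2(4/R)^{k/8}<e^{-\kappa}$.

This bound passes to higher convolution powers. Thus \eqref{nonconc} holds for all $\nu^{*l}$ with $l\ge\log n/\log R$. Flattening a bounded number of times, we find $l\ll\log n/\log R$ with $\|\nu^{*l}\|_2\le n^{-11/8}$ on $SL_2(\Z/n\Z)$. Plancherel's formula gives $n^{1/2}\|\nu\|_{V_n}^{2l}\le n^{1/4}$, which proves \eqref{gap}.

Now expand $F$ in Fourier series on $\PP^+$, and write $F=m(F)1_{\PP^+}+F_1+F_2$, where $F_1$ collects the frequencies whose reduced denominator lies in $(1,\sqrt N]$. Since $(M,q)=1$, we have $\|P_N^+F_1\|_2\ll N^{-1/2}$, and so $\|F_1\|_2\ll N^{-1/2}$ by stability. The function $F_2$ is orthogonal to $V_n$ for $n\le\sqrt N$. Hence
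$$\E(F_2G)=\E(P_R^+F_2\cdot P_R^-G)+O(1/N)\ll R^{-c}+1/N.$$
So $F$ may be replaced by $m(F)1_{\PP^+}$. By symmetry, $G$ may then be replaced by $m(G)1_{\PP^-}$.
\end{proof}

\subsection{Averages of operators}

\begin{lemma}\label{lem:op}
Let $(A_y)$ be a measurable family of matrices of norm at most $2$ and rank at most $D$, indexed by a probability space. Let $1/D\le\eps<1$. Let $(h_i)$ be a finite family of at least $D^6$ functions bounded by $1$, with $|\langle h_i,h_{i'}\rangle|\le\eps$ for $i\ne i'$. Then
$$\E_i\Big\|\int h_i(y)A_y\df y\Big\|\le3\eps^{1/4}.$$
\end{lemma}

\begin{proof}
Call the integral $B_i$. Let $k$ be minimal with $\eps^k\le D^{-2}$, so that $D^{-6}\le\eps^{2k}$. We expand $\operatorname{Tr}(B_iB_i^*)^k$ and use $|\operatorname{Tr}(A_{y_1}A_{y_2}^*\cdots A_{y_{2k}}^*)|\le4^kD$. By Cauchy--Schwarz,
\begin{align*}
\E_i\|B_i\|^{2k}&\le4^kD\int\big|\E_i\,h_i(y_1)\overline{h_i(y_2)}\cdots\overline{h_i(y_{2k})}\big|\df y_1\cdots\df y_{2k}\\
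&\le4^kD\big(\E_{i,i'}|\langle h_i,h_{i'}\rangle|^{2k}\big)^{1/2}\le\sqrt2\cdot4^kD\eps^k\le\sqrt2\cdot4^k\eps^{k/2}.
\end{align*}
We conclude by H\"older's inequality.
\end{proof}

\section{Proof of Theorem \ref{th:tri}}\label{sec:tri}

\subsection{Preparations}
Put $L=\log N$. We may assume that $N$ is large and that $L>\lambda^6$, since otherwise the claim is trivial. Let $s=\lfloor L/\lambda^2\rfloor$, and choose $j$ with $\lambda^3\le2^j<2\lambda^3$.

Take the first $(j+1)s$ primes which exceed $2^8$ and do not divide $q$. There are at most $L$ of them. By Mertens' theorem the largest one, $P$, satisfies
$$\log P\ll\prod_{p\le P}(1-1/p)^{-1}\ll\theta_q\log L=\lambda.$$
Group them into products $M_0,\dots,M_j$ of $s$ primes each, and let $M=M_0\cdots M_j$. Then $\log M\ll L(\log\lambda)/\lambda$, so that $M=N^{o(1)}$ as $N\to\infty$, uniformly in $q$.

We view $F$ and $G$ as the functions $[1:a]\mapsto F(a/q)$ and $[b:1]\mapsto G(b/q)$ on $\PP^+$ and $\PP^-$, extended by zero. Their means are $\int F+O(N^{-3})$ and $\int G+O(N^{-3})$. Translation by an integer of size at most $M^2N$ changes them by $O(N^{-3/2})$ in $L^2$. For $e\mid M$, applying $u^+(Mn)$ to $z$ translates $e\cdot z$ by $eMn$, and applying $u^-(Mn)$ translates it by $Mn/e$. Therefore:
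\begin{equation}\label{stable}
\parbox{0.85\textwidth}{any product of at most $2^{j+1}$ functions $F(e\cdot z)$, $e\mid M$, or their conjugates, is $+$-stable; the same products formed with $G$ are $-$-stable.}
\end{equation}

Convolve $H$ with a smooth bump function of radius $N^{-c_0}/2$ on $SL_2(\R)$. The resulting function has Lipschitz norm $O(N^{c_0})$. Its difference with $H$ is bounded by the convolution of the same bump with $y\mapsto\operatorname{diam}H(B(y,N^{-c_0}))$. By Lemma \ref{lem:spec}(3), the error made in the theorem is $\ll\theta_q^2(\varpi(H,N^{-c_0})+N^{-1})$.

The constant part of $H$ gives the main term, by Lemma \ref{lem:bil}. We may thus assume that $\int H=0$, $|H|\le1$ and $\|H\|_{\Lip}\ll N^{c_0}$. It suffices to prove that for some absolute $c>0$,
\begin{equation}\label{goal}
\beta:=\big|\E_{z\in\PP}\,\Phi(z)\big|\ll\e^{-cL/\lambda^5},\qquad\Phi(z)=F(z)G(z)H(y_z).
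\end{equation}
Indeed, the normalising factor $|\PP|/\varphi(q)\le\lambda^2$ is absorbed, because $L>\lambda^6$.

\subsection{Amplification}
A Hamming ball of radius $s/4$ occupies a proportion at most $\e^{-s/8}$ of $\{0,1\}^s$. We can therefore choose, for each $i$, a set $\cL_i$ of at least $\e^{s/8}$ divisors of $M_i$, any two of which differ in at least $s/4$ primes.

Let $\ell\ne\ell'$ belong to $\cL_i$. One of $\ell/(\ell,\ell')$ and $\ell'/(\ell,\ell')$ has at least $s/8$ prime factors. Taking it as $e$ in Lemma \ref{lem:spec}(1), we obtain
\begin{equation}\label{split}
\Big|\int(f\circ\pi_\ell)(f'\circ\pi_{\ell'})-\int f\int f'\Big|\le2^{-s/8}
\end{equation}
for all $f,f'$ bounded by $1$ on $X_{M/M_i}$.

Let $\Psi(z)=\E_{e\in\cL_0}\Phi(e\cdot z)$. Dilations permute $\PP$, so $|\E\Psi|=\beta$. Pick $\ell_{i,0},\ell_{i,1}\in\cL_i$ independently for $1\le i\le j$. For $\omega\in\{0,1\}^j$ put $\ell_\omega=\prod_i\ell_{i,\omega_i}$, and let $\mathcal C^\omega$ be complex conjugation applied $\sum\omega_i$ times. Applying Cauchy--Schwarz $j$ times gives
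$$\E_\ell\,\E_z\prod_\omega\mathcal C^\omega\Psi(\ell_\omega\cdot z)\ge\beta^{2^j}.$$
The choices with $\ell_{i,0}=\ell_{i,1}$ for some $i$ contribute at most $j\e^{-s/8}$. We may thus fix a choice with $\ell_{i,0}\ne\ell_{i,1}$ for all $i$, such that
\begin{equation}\label{amp}
\beta^{2^j}\le j\e^{-s/8}+\big|\E_\be\,\E_z\,F_\be(z)G_\be(z)h_\be(y_z)\big|.
\end{equation}
Here we have expanded $\Psi$ and used \eqref{equiv}. The index $\be=(e_\omega)$ runs over $\cL_0^{\{0,1\}^j}$, and
$$F_\be(z)=\prod_\omega\mathcal C^\omega F(\ell_\omega e_\omega\cdot z),\qquad h_\be=\prod_\omega\mathcal C^\omega H\circ\pi_{\ell_\omega e_\omega},$$
with $G_\be$ defined in the same way as $F_\be$. There are at least $\exp(2^js/8)\ge N^6$ indices $\be$.

To estimate $\langle h_\be,h_{\be'}\rangle$, we separate the factors according to $\omega_j$, then $\omega_{j-1}$, and so on. This uses \eqref{split} $2^j-1$ times, and leaves the product
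$$\prod_\omega\mathcal C^\omega\langle H\circ\pi_{e_\omega},H\circ\pi_{e'_\omega}\rangle.$$
If $\be\ne\be'$, one of these factors is at most $2^{-s/8}$ in modulus, by \eqref{split} and $\int H=0$. Hence
\begin{equation}\label{orth}
|\langle h_\be,h_{\be'}\rangle|\le\eps:=2^{j-s/8}\qquad(\be\ne\be').
\end{equation}

\subsection{Localisation on $X_M$}
Let $\rho=N^{-2c_0}$. Let $K_y(y')\ge0$ be the kernel, with respect to $\mu$ on $X_M$, of convolution by a smooth bump function of radius $\rho$. It has integral $1$ in each variable.

Call $y=(\Lambda,\Lambda')$ \emph{thick} if $\Lambda$ has no nonzero vector shorter than $\rho$. The other points have measure $O(\rho^2)$. For thick $y$, we have $\|K_y\|_{\Lip}\ll(M/\rho)^{O(1)}\le N^{C_0c_0}$, with $C_0$ absolute.

Write $P^\pm=P_N^\pm$ and $K_y^\circ(z)=K_y(y_z)$. For thick $y$, we apply \eqref{equiv}, then Lemma \ref{lem:spec}(3), and then Lemma \ref{lem:spec}(2). This gives
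$$\|P^\pm K_y^\circ-1\|_2^2\ll N^{2C_0c_0-1/3}+N^{O(1)}q^{-1/20}.$$
The same bound holds for $P^\pm(P^\pm)^*K_y^\circ-1$, since $(P^\pm)^*$ is an averaging operator commuting with $P^\pm$.

Define $k_y(z)=K_y^\circ(z)$ if $y$ is thick and $P^\pm(P^\pm)^*K_y^\circ(z)\le2$ for both signs, and $k_y(z)=0$ otherwise. If $c_0$ is small enough, Chebyshev's inequality and Lemma \ref{lem:spec}(3) give $\E k_y=1+O(N^{-1/4})$ for thick $y$. Consequently
$$\int\E(K_y^\circ-k_y)\df\mu(y)\ll\rho^2+N^{-1/4}.$$
As $\|h_\be\|_{\Lip}\ll2^jMN^{c_0}$, we may replace $h_\be(y_z)$ in \eqref{amp} by
$$\tilde h_\be(z)=\int h_\be(y)k_y(z)\df\mu(y),$$
at the cost of an error $O(N^{-c_0/2})$. Note that $|\tilde h_\be|\le1$.

View $k_y$ as a multiplication operator. Schur's test, with the test function $k_y^{1/2}$, shows that $k_y^{1/2}P^\pm(P^\pm)^*k_y^{1/2}$ has norm at most $2$. Thus $\|k_y^{1/2}P^\pm\|\le\sqrt2$, and
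\begin{equation}\label{two}
\|(P^-)^*k_yP^+\|\le2\qquad(y\in X_M).
\end{equation}

\subsection{Reduction of the dimension}
Let $D=N^{\delta_0/4}$. The positive operator $\mathcal Kf=\E_\be\langle f,F_\be\rangle F_\be$ on $L^2(\PP)$ has trace at most $1$. Let $\Pi$ be its spectral projection onto the eigenvalues $\ge1/D$, which has rank at most $D$. We have $\Pi F_\be=\mathcal Kf$ for some $f$ with $\|f\|_2\le D$, so
\begin{equation}\label{comb}
\Pi F_\be=\E_{\be'}\,c(\be,\be')F_{\be'},\qquad|c(\be,\be')|\le D.
\end{equation}
The remainders $F'_\be=F_\be-\Pi F_\be$ satisfy
$$\E_{\be,\be'}|\langle F'_\be,F'_{\be'}\rangle|^2=\operatorname{Tr}\big((1-\Pi)\mathcal K^2\big)\le1/D.$$

Fix $y$. We expand the square below, and apply Lemma \ref{lem:bil} to each term arising from \eqref{comb}, as \eqref{stable} allows. Recombining the main terms, we find
$$\big\|\E_\be\,h_\be(y)F'_\be G_\be\big\|_2^2\le\E_{\be,\be'}|\langle F'_\be,F'_{\be'}\rangle|+O(D^2N^{-\delta_0})\ll D^{-1/2}.$$
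Multiplying by $k_y$ and integrating over $y$, we obtain
$$\E_\be\,\E(F'_\be G_\be\tilde h_\be)\ll N^{C_0c_0}D^{-1/4}\ll N^{-c_0},$$
provided $c_0$ is small enough in terms of $\delta_0$.

In the remaining term $\E(\Pi F_\be\cdot G_\be\tilde h_\be)$, we replace $\Pi F_\be$ by $P^+\Pi F_\be$ and $G_\be$ by $P^-G_\be$. By \eqref{stable} and \eqref{comb} the error is $O(D/N)$. The result is bounded by
$$\Big\|\int h_\be(y)A_y\df\mu(y)\Big\|,\qquad A_y=(P^-)^*k_yP^+\Pi.$$
We have $1/D\le\eps<1$, since $s=o(L)$ and $s\gg\lambda^4$. By \eqref{orth} and \eqref{two}, Lemma \ref{lem:op} applies. Hence \eqref{amp} becomes
$$\beta^{2^j}\ll j\e^{-s/8}+N^{-c_0/2}+\eps^{1/4}\ll\e^{-s/50}.$$
Since $s/2^j\gg L/\lambda^5$, this proves \eqref{goal}.\qed

\section{Cutting the continued fraction}

We may assume $t_0\le1$. Put $w_j=\e^{i\langle t,\phi_j\rangle}$. By \eqref{hyp}, with $\kappa=\kappa_0\lambda_0/4$, we have for $x,x'\in I_n$
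\begin{equation}\label{w}
w_j(x)-1\ll\|t\|n^{2/\alpha_0},\qquad w_j(x)-w_j(x')\ll n^{1/2}|x-x'|^\kappa.
\end{equation}

Let $a/q=[0;n_1,\dots,n_r]$. Denote by $q_{-1}=0,\ q_0=1,\ q_1,\dots$ the denominators of the convergents, and by $b_0=q,\ b_1=a,\ b_2,\dots$ the successive remainders. Then $T^{j-1}(a/q)=b_j/b_{j-1}$ and $q_jb_j\ge q/2$.

Call a basis of a planar lattice \emph{reduced} if it has the form
\begin{equation}\label{red}
(u,\epsilon b),\ (u',-\epsilon b'),\qquad0<u'<u,\quad0<b<b',\quad\epsilon=\pm1.
\end{equation}
The reduced bases of $\sqrt q\Lambda_a$ are exactly those with
$$(u,u',b,b',\epsilon)=(q_{j-1},q_{j-2},b_j,b_{j-1},(-1)^{j-1}),\qquad j\le r,\quad q_{j-1}\ge2.$$
This is Heilbronn's correspondence. Given a basis, one recovers $n_{j-1},\dots,n_1$ as the expansion of $u'/u$ whose length has the parity prescribed by $\epsilon$, and $n_j,\dots,n_r$ as the expansion of $b/b'$.

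Fix a large integer $Q$ and numbers $1\le L_0<\dots<L_B\le\frac14\log Q$. Put $Z_i=\sqrt Q\,\e^{-L_i}$, and let $Q\le q\le2Q$. The \emph{depth} of an index $j$ is $\min(q_j,b_{j-1})$. Since $Z_0^2<q/2$, an index of depth at most $Z_0$ is either \emph{early} ($q_j\le Z_0$) or \emph{late} ($b_{j-1}\le Z_0$), but not both. For $\cS\subset(0,\infty)$, let $W_\cS(a/q)$ be the product of the factors $w_j(b_j/b_{j-1})$ whose depth lies in $\cS$.

\subsection{Products with a gap}

\begin{lemma}\label{lem:cut}
There is $c_1>0$, depending only on $\kappa$, with the following property. Let $\cS$ be obtained from $(0,\infty)$ by removing some of the intervals $(Z_l,Z_{l-1}]$, among them $(Z_i,Z_{i-1}]$. There are functions $F,G$ independent of $q$, and functions $H_q$, all bounded by $1$, such that
$$W_\cS(a/q)=F(a/q)G(\bar a/q)H_q(\Lambda_a)$$
for all but $O(q/Z_B)$ values of $a$. Moreover,
\begin{align*}
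\varpi(F,h)+\varpi(G,h)&\ll(Z_i^2h)^\kappa,\\
\varpi(H_q,\rho)+\int|H_q-H_Q|&\ll\rho^{c_1}\qquad\big(q/Q-1\le\rho\le\e^{-L_{i-1}/c_1}\big).
\end{align*}
\end{lemma}

\begin{proof}
We may assume that $Z_i^2h\le1$ and that $\rho$ is small.

Let $F(x)$ be the product of $w_j(T^{j-1}x)$ over those $j$ with $q_j(x)\in\cS\cap(0,Z_i]$. We view it as a product over words. A word of length $j$, continuant $u$ and last digit $n$ contributes a factor equal to $1$ outside its cylinder. That cylinder has length at most $u^{-2}$, and on it $|(T^{j-1})'|\le4u^2$. By \eqref{w}, the word contributes $O(h+u^{-2}n^{1/2}(u^2h)^\kappa)$ to $\varpi(F,h)$. There are $O((Y/n)^2)$ words with last digit $n$ and continuant at most $Y$. Summing over $n$ and over dyadic ranges of $u$ gives the bound for $F$.

Next fix coprime integers $0<b<b'\le Z_0$ and a sign $\epsilon$, and put $y=\epsilon\bar a/q$. The vectors \eqref{red} lie in $\sqrt q\Lambda_a$ when $u=q(by-k)$ and $u'=q(k'-b'y)$ for some integers $k,k'$. They then form a reduced basis exactly when
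\begin{equation}\label{arc}
k'b-kb'=1,\qquad\frac{k+k'}{b+b'}<y<\frac{k'}{b'}.
\end{equation}
Thus $(b,b',\epsilon)$ occurs if and only if $\bar a/q$ lies in a certain arc of length $1/(b'(b+b'))$, which does not depend on $q$. The product of the late factors of depth in $\cS\cap(0,Z_i]$ is therefore a step function $G(\bar a/q)$ with $O(Z_i^2)$ jumps.

Finally, for $\Lambda\in X$, call a reduced basis \emph{relevant} if
$$\sqrt q\,\min(u'+nu,\ b')\in\cS\cap(Z_{i-1},\infty),\qquad n=\lfloor b'/b\rfloor.$$
Let $H_q(\Lambda)$ be the product, over the relevant bases, of $w_1(b/b')$ if $\epsilon=1$ and $w_2(b/b')$ if $\epsilon=-1$. At $\Lambda_a$ this accounts for all remaining factors, unless $q_{j-1}=1$ and $q_j>Z_{i-1}$ for some $j$. In that case $a/q$ is within $1/Z_B$ of an integer.

Put $E=2\e^{L_{i-1}}$ and $K=\rho^{-2c_1}$. As $ub'+u'b=1$, a relevant basis has $u,b\le E$. Call $\Lambda$ \emph{exceptional} if it has a nonzero vector of one of two kinds:
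\begin{itemize}
\item one coordinate is at most $2/K$ and the other at most $2E$ in size;
\item the length is at most $K^4$, and a coordinate is within $\rho K^5$ of $0$ or of some $\pm Z_l/\sqrt q$.
\end{itemize}
By Siegel's mean value formula, these lattices have measure $\ll E/K+\rho K^9\ll\rho^{c_1}$.

Suppose that $\Lambda$ is not exceptional. Then the relevant bases of any lattice within distance $\rho$ of $\Lambda$ have $u,b\ge1/K$, hence $b'\le K$ and $n\le K^2$. For a basis $(v,v')$, the value of $n$ and the properties of being reduced and relevant are decided by comparing coordinates of $v$, $v-v'$ and $v'+kv$ ($0\le k\le K^2+1$) with $0$ and the $\pm Z_l/\sqrt q$. None of these comparisons changes when $\Lambda$ moves by $\rho$, or when $q$ is replaced by $Q$. There are $K^{O(1)}$ relevant bases, and by \eqref{w} each factor varies by $\ll K^{O(1)}\rho^\kappa$. The bounds for $H_q$ follow when $c_1$ is small enough.
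\end{proof}

\subsection{Large digits}

\begin{lemma}\label{lem:large}
Let $k\ge1$ and $n_0\ge1$. The number of $a$ having $k$ early indices, or $k$ late indices, of depth in $(Z_B,Z_0]$ and with $n_j>n_0$, is $O(q(L_B/n_0)^k)$.
\end{lemma}

\begin{proof}
Write $u(\gamma)$ for the continuant of a word $\gamma$. In the early case, the expansion begins with a word $\gamma=\gamma_1m_1\cdots\gamma_km_k$, where the $m_l$ are digits exceeding $n_0$, and
$$u(\gamma)\le Z_0,\qquad Z_B/2<u(\gamma_1)m_1\le Z_0,\qquad u(\gamma_l)\le Z_0/Z_B\quad(l\ge2).$$
Each such $\gamma$ occurs for $\ll q/u(\gamma)^2\le q\prod_l(u(\gamma_l)m_l)^{-2}$ values of $a$. At most $2u$ words have continuant $u$. So each sum over $\gamma_l$ is $O(L_B)$, and each sum over $m_l$ is $O(1/n_0)$. The late case is identical after reversing the words, using the arcs \eqref{arc} in place of cylinders.
\end{proof}

\section{Proof of Theorem \ref{th:main}}

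We prove the theorem for the denominator $Q$, by comparing it with the denominators $q$ in the range $Q\le q\le Q+Y$, where $Y=\lfloor Q^{1-\delta/2}\rfloor$. We may assume that $\delta\le1/2$ in \eqref{BD}, that $t\ne0$ is small, and that $Q$ is large in terms of $A$.

Put $\eta=\min(\alpha_0/8,1/4)$, $C=100/\eta$ and $n_0=\|t\|^{-\eta}$. Let $B=4k$, with $k$ large in terms of $A$. Let $C_1$ be large in terms of $\kappa$, and define
$$L_B=\min\big(n_0^{1/2},\ \min(c_0,\delta/2)\log Q\big),\qquad L_i=C_1^{2(i-B)}L_B.$$
Then $L_0$ is large. We claim that there is a number $\mathcal M\ll1$, independent of $q$, such that
\begin{equation}\label{claim}
\E_q^*\big(\e^{i\langle t,S\rangle}\big)=\mathcal M+O\big((\theta_q^C\|t\|)^A+Q^{-1/(\log\log Q)^{13}}\big).
\end{equation}
This is trivial when $\theta_q^C\|t\|\ge1$, so we suppose that $\theta_q\le n_0^{1/100}$.

Write $W_i=W_{(Z_i,Z_{i-1}]}$. On expanding the product, we have the identity
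\begin{equation}\label{ie}
W_{(0,Z_B]\cup(Z_0,\infty)}\prod_{i=1}^B(W_i-1)=\e^{i\langle t,S\rangle}+\sum_\cS\pm W_\cS,
\end{equation}
where $\cS$ runs over the $2^B-1$ sets considered in Lemma \ref{lem:cut}.

Each $W_i$ has $O(L_B)$ factors, since $q_{j+2}\ge2q_j$ and $b_j\ge2b_{j+2}$. If all its digits are at most $n_0$, then $W_i-1\ll\|t\|^{1/2}$ by \eqref{w}. Either this holds for $2k$ values of $i$, or $a$ is counted by Lemma \ref{lem:large}. The mean of the left side of \eqref{ie} is therefore
$$\ll\|t\|^k+\theta_qn_0^{-k/2}\ll\|t\|^A.$$

Now let $\cS$ omit $(Z_i,Z_{i-1}]$. Take $N=\e^{C_1L_{i-1}}$ and $\rho=N^{-c_0}$. Then
$$N\le q^{c_0},\qquad Z_i^2N^3/q\le N^{3-2C_1},\qquad q/Q-1\le\rho\le\e^{-L_{i-1}/c_1}.$$
So Theorem \ref{th:tri} applies to the functions of Lemma \ref{lem:cut}, and gives
$$\E_q^*(W_\cS)=\int F\int G\int H_Q+O\Big(\theta_q^2\e^{-L_0}+\exp\Big(-\frac{L_0}{(\theta_q\log L_B)^6}\Big)+Q^{-1/5}\Big).$$
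The main term does not depend on $q$. If $L_B=n_0^{1/2}$, the first two error terms are $O(\exp(-n_0^{1/3}))=O(\|t\|^A)$. Otherwise $L_0\gg\log Q$, and since $\theta_q\ll\log\log Q$ they are $O(Q^{-1/(\log\log Q)^{13}})$. This proves \eqref{claim}.

It remains to identify $\mathcal M$. Letting $Q\to\infty$ in \eqref{BD} shows that $\operatorname{Re}U\le0$. Hence \eqref{BD} gives
$$\sum_{x\in\Omega_Q}\e^{i\langle t,S(x)\rangle}=\frac3{\pi^2}\e^{V(t)}Q^{2+U(t)}+O(Q^{2-\delta}).$$
We subtract this from the same formula at $Q+Y$. The average of the left side of \eqref{claim} over $Q<q\le Q+Y$, with weights $\varphi(q)$, is thus
$$\big(1+\tfrac12U(t)\big)\e^{V(t)}Q^{U(t)}+O(Q^{-\delta/2}).$$
The function $\theta_q^{CA}$ has bounded mean on this range. So $\mathcal M$ equals the last main term up to $O(\|t\|^A+Q^{-1/(\log\log Q)^{13}})$. Taking $q=Q$ in \eqref{claim} completes the proof.\qed

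\section{Applications}

\begin{proof}[Proof of Corollary \ref{cor}]
Fix $\eta\in(0,1)$ with $k+\eta<\alpha$. If $a/q$ has a digit $\ge n$, then for some $1\le u<q$ the distance from $ua/q$ to $\Z$ lies in $(0,1/(nu)]$. This holds for $O(q(\log q)/n)$ values of $a$. Since $|S|\ll(\log q)\max_jn_j^{1/\alpha}$, we get $\E_q^*|S|^{k+\eta}\ll(\log q)^{O(1)}$. Therefore
\begin{equation}\label{taylor}
\E_q^*(\e^{itS})=\sum_{l\le k}\frac{(it)^l}{l!}\E_q^*(S^l)+O\big(|t|^{k+\eta}(\log q)^{O(1)}\big),
\end{equation}
and the same holds for the average over $\Omega_Q$.

Let $h>0$ be small and $Q=\lceil h^{-(k+1)/\delta}\rceil$. Take logarithms in \eqref{BD} at $Q$ and at $Q^2$. It follows that on $[-h,h]$, each of $U$ and $V$ is within $O(h^{k+\eta/2})$ of a polynomial of degree at most $k$. When $h$ is halved, the coefficient of $t^l$ in this polynomial changes by $O(h^{k-l+\eta/2})$. So $U$ and $V$ have Taylor expansions at $0$ with remainder $O(|t|^{k+\eta/2})$.

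For $|t|\le1/\log q$, the main term of Theorem \ref{th:main} thus has an expansion of the form \eqref{taylor}, with $\eta/2$ in place of $\eta$. Its coefficients are polynomials in $\log q$, and those of its logarithm are affine in $\log q$.

Take $A=k+1$ and define $h$ by $h^{k+1}=q^{-1/(\log\log q)^{13}}$. By Theorem \ref{th:main}, the two Taylor polynomials differ by $O(h^{k+\eta/2}(\log q)^{O(1)})$ on $[-h,h]$. Their coefficients therefore differ by $O(h^{\eta/2}(\log q)^{O(1)})$. The same then holds for the cumulants, and this bound is $O(\mathcal E(q))$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:euclid}--\ref{th:smooth}]
Theorem \ref{th:euclid} is the case $\phi_j=1$ of Corollary \ref{cor}.

By \cite[Section 9.1]{BD}, we have $\langle x\rangle_f=\langle0\rangle_f+S(x)$, with bounded complex-valued costs which depend on the parity of $j$ and satisfy \eqref{hyp}. We apply Corollary \ref{cor} to real linear combinations of the real and imaginary parts of $S$. Theorem \ref{th:symb} follows by polarisation.

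For Theorem \ref{th:smooth}, we use Fourier inversion. The range $|t|>\Delta^{-1/2}$ is negligible on both sides, by the decay of $\hat g$. In the remaining range we apply Theorem \ref{th:main} with a large exponent.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABH} C. Aistleitner, B. Borda and M. Hauke, \emph{On the distribution of partial quotients of reduced fractions with fixed denominator}, Trans. Amer. Math. Soc. 377 (2024), 1371--1408.

\bibitem{BV} V. Baladi and B. Vall\'ee, \emph{Euclidean algorithms are Gaussian}, J. Number Theory 110 (2005), 331--386.

\bibitem{BD} S. Bettin and S. Drappeau, \emph{Limit laws for rational continued fractions and value distribution of quantum modular forms}, Proc. London Math. Soc. 125 (2022); arXiv:1903.00457.

\bibitem{BFK} V. Blomer, \'E. Fouvry, E. Kowalski, Ph. Michel, D. Mili\'cevi\'c and W. Sawin, \emph{The second moment theory of families of $L$-functions}, Mem. Amer. Math. Soc. 282 (2023).

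\bibitem{BG} J. Bourgain and A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $SL_2(\mathbb F_p)$}, Ann. of Math. 167 (2008), 625--642.

\bibitem{BGS} J. Bourgain, A. Gamburd and P. Sarnak, \emph{Affine linear sieve, expanders, and sum-product}, Invent. Math. 179 (2010), 559--644.

\bibitem{By} V. A. Bykovskii, \emph{Estimate for dispersion of lengths of continued fractions}, J. Math. Sci. 146 (2007).

\bibitem{Ca} \emph{The Cauchy distribution of fixed-denominator Dedekind sums}, preprint, arXiv:2612.39726.

\bibitem{COU} L. Clozel, H. Oh and E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. 144 (2001), 327--351.

\bibitem{DKMS} O. David, T. Kim, R. Mor and U. Shapira, \emph{On the rate of convergence of continued fraction statistics of random rationals}, arXiv:2401.15586.

\bibitem{ELS} M. Einsiedler, M. Luethi and N. Shah, \emph{Primitive rational points on expanding horocycles in products of the torus with the modular surface}, Ergodic Theory Dynam. Systems 41 (2021).

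\bibitem{FKM} \'E. Fouvry, E. Kowalski and Ph. Michel, \emph{Algebraic twists of modular forms and Hecke orbits}, Geom. Funct. Anal. 25 (2015), 580--657.

\bibitem{He} H. Heilbronn, \emph{On the average length of a class of finite continued fractions}, in Number Theory and Analysis, Plenum, 1969, 87--96.

\bibitem{HK} B. Host and B. Kra, \emph{Nonconventional ergodic averages and nilmanifolds}, Ann. of Math. 161 (2005), 397--488.

\bibitem{KL} T. Kim and J. Lee, \emph{Fixed denominator central limit theorems}, arXiv:2612.32020.

\bibitem{MMS} N. G. Moshchevitin, B. Murphy and I. D. Shkredov, \emph{On Korobov bound concerning Zaremba's conjecture}, arXiv:2212.14646.

\bibitem{Po} J. W. Porter, \emph{On a theorem of Heilbronn}, Mathematika 22 (1975), 20--28.

\bibitem{Ve} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010), 989--1094.

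\bibitem{Zh} X. Zhang, \emph{Expansion in $SL_2(\Z/q\Z)$ and Zaremba's conjecture}, arXiv:2605.02518.

\end{thebibliography}

\end{document}
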